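\documentclass[12pt,leqno]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[theo]{Remark}
\theoremstyle{definition}
\newtheorem{defn}[theo]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\sym}{\operatorname{sym}}
\newcommand{\re}{\operatorname{Re}}

\title[Restriction of Maass forms to the split torus]{Sharp restriction bound for Hecke--Maass forms and application to the mass equidistribution on the split torus}
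\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\varphi$ be a normalized even Hecke--Maass cusp form for $\mathrm{SL}_2(\Z)$ with spectral parameter $T$. We prove that the $L^2$ norm of $\varphi$ on a fixed segment of the imaginary axis is bounded independently of $\varphi$. The previous bound was $T^\epsilon$. We also prove that the mass equidistributes on the axis, as conjectured by Young, along every sequence with $L(1,\sym^2\varphi)\log T\to\infty$. So any unbounded improvement of the Goldfeld--Hoffstein--Lieman bound implies the conjecture, and at most $O(\log\log Y)$ forms with $T\le Y$ violate it by a fixed amount. For the norm over the whole axis we obtain the conjectured asymptotic formula for all forms. The results are unconditional. The main tool is a test vector made of diagonal translates of $\varphi$, which cancels the small Euler factors of $L(s,\varphi)$ on the line $\re s=1$.
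\end{abstract}
\maketitle

\section{Introduction}

In \cite{Hu} Hu considered the restriction of the mass of a newform to a fixed torus of $\mathrm{GL}_2$. By comparing the local toric integrals of different diagonal translates of newforms, he obtained equidistribution on a nonsplit torus in the depth aspect. The model for this is the restriction problem in the eigenvalue aspect. There the general theorems \cite{DZ} \cite{ToZ} apply only to a subsequence of density one, while for Hecke eigenforms one wants a statement about every form.

The basic case is the split torus. Let $\varphi$ be a real, even Hecke--Maass cusp form for $\mathrm{SL}_2(\Z)$, with eigenvalue $1/4+T^2$ and Hecke eigenvalues $\lambda(n)$, normalized by $\frac3\pi\int\varphi^2y^{-2}dxdy=1$. Young \cite[Conjecture 1.1]{Yo} predicted that for compactly supported test functions $\psi$,
\begin{equation}\label{eq:young}
\int_0^\infty\varphi(iy)^2\psi(y)\frac{dy}{y}\longrightarrow2\int_0^\infty\psi(y)\frac{dy}{y}\qquad\text{as }T\to\infty,
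\end{equation}
and he proved the analogue for Eisenstein series. This does not follow from the quantum unique ergodicity (QUE) theorem \cite{Li} \cite{So}. Sun and Zhang recently obtained (\ref{eq:young}) for a density one family \cite{SZ1}, and for all forms under the generalized Lindel\"of hypothesis \cite{SZ2}. The latter paper also reports a conditional approach of Humphries. A level aspect analogue is in \cite{Guo}.

For individual forms, the left side of (\ref{eq:young}) was not known to be bounded. Ghosh, Reznikov and Sarnak \cite{GRS} proved the upper bound $T^\epsilon$. Lower bounds of the right order are due to them and to Jang and Jung \cite{JJ}.

\subsection{Restriction norms and mass equidistribution}
We prove three results. None of them assumes the Ramanujan conjecture or the Lindel\"of hypothesis.
\begin{enumerate}
\item[(i)] For fixed $0<a<b$ and every $\varphi$,
$$\int_a^b\varphi(iy)^2\frac{dy}{y}\asymp_{a,b}1.$$
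See Theorem \ref{thm:bound}. The new part is the upper bound.
\item[(ii)] The limit (\ref{eq:young}) holds along every sequence with $L(1,\sym^2\varphi)\log T\to\infty$. The two sides of (\ref{eq:young}) differ by more than $\epsilon$ for at most $O_{\psi,\epsilon}(\log\log Y)$ of the $\asymp Y^2$ forms with $T\le Y$. See Theorem \ref{thm:equi} and Corollary \ref{cor:count}.
\item[(iii)] As $T\to\infty$ through all even forms,
$$\int_0^\infty\varphi(iy)^2\frac{dy}{y}\sim4\Big(\log T+\frac{L'}{L}(1,\sym^2\varphi)\Big)\asymp\log T.$$
See Theorem \ref{thm:axis}. This is the case $\alpha=0$ of \cite[Conjecture 1.3]{Yo} for Maass forms.
\end{enumerate}

By \cite{GHL} we always have $L(1,\sym^2\varphi)\log T\gg1$. So (ii) leaves (\ref{eq:young}) open only for a sequence which attains this lower bound up to a constant. Along such a sequence $\sum_{p\le T}\lambda(p)^2/p$ would stay bounded. No such sequence is expected to exist, but we cannot exclude it. We do not treat nonsplit tori, that is, closed geodesics.

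\subsection{Test vectors for the glancing range}
We sketch the proof. The Mellin transform of $\varphi(iy)$ is the completed $L(1/2+it,\varphi)$. Frequencies with $T-|t|\asymp\theta^2T$ correspond to geodesics crossing the axis at an angle of order $\theta$. When $\theta$ is bounded below, QUE gives the main term, as in \cite{CTZ} \cite{JJ}. When $\theta^2T$ is at most a small power of $T$, the subconvex bound of \cite{MV} suffices. Between these lie about $\log T$ dyadic ranges of $\theta$, which form the glancing range. In each of them one needs cancellation in $\lambda(n)n^{-iT}$, for $n\asymp\theta T$, over most intervals of length $1/\theta$. We collect these ranges into blocks $X\le1/\theta<X^{1.1}$.

For a given block we replace $\varphi$ by a truncation of $\sum_\ell\mu(\ell)\lambda(\ell)\ell^{-3/2}\varphi(z/\ell)$. This is a small perturbation, and by the symmetry $y\mapsto1/y$ it is enough to bound it on $y\ge1$. There we can move to the line $\re s=1$, where the new vector turns each small Euler factor $L_p$ into roughly $L_p/\overline{L_p}$. Hence only integers without small prime factors remain, and a sieve gives a saving. The device is close in spirit to Heath-Brown's use of Jensen's formula \cite{HB}. The block is bounded by $e^{-D(X)/16}+X^{-1/10}$, where
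\begin{equation}\label{eq:D}
D(X)=\sum_{p\le X}\frac{\lambda(p)^2}{p}+\sum_{X<p\le T}\frac{(|\lambda(p)|-1)^2}{p}.
\end{equation}
Since $D(X)$ can be small for only boundedly many blocks, this gives (i).

The sieve step follows Holowinsky \cite{Ho} and Nair--Tenenbaum \cite{NT}, with an eighth moment bound for $\lambda(p)$ in place of the Ramanujan conjecture. The same substitute is used in the recent proof of effective QUE in \cite{EQ1}; see also \cite{EQ2}.

For (ii) we need a further saving when $D(X)$ is bounded. We extract a prime factor by Ramar\'e's identity, as in \cite{MR}. The available primes are much larger than the length of the intervals, so the mean value theorem for Dirichlet polynomials is too weak. We use instead a spectral bound for a divisibility graph, in the spirit of \cite{HR}.

\subsection{Organization of the paper}
Section 2 fixes notations and collects known estimates. In Section 3 we treat the frequencies outside the glancing range. Section 4 contains the sieve bound. In Section 5 we construct the test vector and bound a block, and in Section 6 we improve this when $D(X)$ is bounded. The results (i)--(iii) are proved in Section 7.

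\section{Notations and previous results}

We assume that $T$ is large and write $\cL=L(1,\sym^2\varphi)$. Implied constants are absolute unless stated otherwise. For a function or a measure on $\R$ we put $\hat g(t)=\int e^{itu}g(u)du$. The unit mass at $x$ is $\delta_x$. For a set $I$ of primes, $\Omega_I(n)$ is the number of prime factors of $n$ in $I$, counted with multiplicity.

\subsection{The restriction to the torus}
Put $f(u)=\varphi(ie^u)$. This function is real and even. Put also
$$\kappa(u)=2\rho K_{iT}(2\pi e^u),\qquad w(u)=e^{u/2}\kappa(u),\qquad\rho^2=\frac{2\pi\cosh\pi T}{3\cL}.$$
For the proper sign of $\rho$, the Fourier expansion of $\varphi$ gives
\begin{equation}\label{eq:f}
f(u)=\sum_{n\ge1}\frac{\lambda(n)}{\sqrt n}w(u+\log n),\qquad\hat f(t)=L(\tfrac12+it,\varphi)\hat w(t).
\end{equation}
Here
\begin{equation}\label{eq:w}
\hat w(t)=\frac{\rho}{2}\pi^{-\frac12-it}\Gamma\Big(\frac14+\frac{i(t+T)}2\Big)\Gamma\Big(\frac14+\frac{i(t-T)}2\Big),\qquad\int_\R w^2=\frac{2\zeta(2)}{\cL}.
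\end{equation}
Let $C(t)=(1+|t+T|)(1+|t-T|)$. By Stirling's formula,
\begin{equation}\label{eq:stirling}
|\hat w(t)|^2\ll\cL^{-1}C(t)^{-1/2}e^{-\pi\max(0,|t|-T)}.
\end{equation}
Michel and Venkatesh \cite[Theorem 1.1]{MV} proved that $L(1/2+it,\varphi)\ll C(t)^{1/4-d_0}$ for an absolute $d_0\in(0,1/10)$. Thus
\begin{equation}\label{eq:subconvex}
|\hat f(t)|^2\ll\cL^{-1}T^{-2d_0}e^{-\pi\max(0,|t|-T)}.
\end{equation}

We use QUE in its microlocal form \cite{Li} \cite{So}. Take a compactly supported semiclassical pseudodifferential operator on the upper half plane, with $\hbar=1/T$. Its expectation in $\varphi$ tends to the integral over the plane of the mean of its symbol on the unit cotangent circles.

\subsection{Hecke eigenvalues}
Let $\alpha_p\ge1$ be the larger absolute value of the two Satake parameters at $p$. Then $|\lambda(p^k)|\le(k+1)\alpha_p^k$. Also $\alpha_p=1$ if $|\lambda(p)|\le2$, and $\alpha_p\le|\lambda(p)|$ otherwise.

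\begin{lem}\label{lem:hecke}
We have $\alpha_p\le p^{7/64}$, and
\begin{align}
\sum_p\frac{\alpha_p^8\log p}{p^{1+1/\log T}}&\ll\log T,\label{eq:eighth}\\
\sum_{n\le x}\lambda(n)^2&\ll\cL\,x\,(1+T/x)^{0.51}\qquad(x>0).\label{eq:RS}
\end{align}
\end{lem}
\begin{proof}
The first bound is that of Kim and Sarnak \cite{Kim}. The fourth symmetric power of a level one form is cuspidal \cite{Kim} \cite{KS}, and $\alpha_p^8\le1+\lambda(p^4)^2$. So (\ref{eq:eighth}) is the Rankin--Selberg bound \cite[Lemma 2.3]{ST} applied to $\sym^4\varphi$. For $x\ge T$, (\ref{eq:RS}) is \cite[Theorem 3.2]{Iw}. For $x<T$, combine this with Soundararajan's inequality \cite{So}
$$\sum_{n\le T/y}\lambda(n)^2\ll\frac{1+\log y}{\sqrt y}\sum_{n\le T}\lambda(n)^2\qquad(1\le y\le T).\qedhere$$
\end{proof}

\begin{lem}\label{lem:L1}
We have $\cL\asymp\exp\big(\sum_{p\le T}(\lambda(p)^2-1)/p\big)$, and
$$S:=\frac1\cL\sum_{n\le T}\frac{\lambda(n)^2}{n}\asymp\log T.$$
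\end{lem}
\begin{proof}
Write $L(s)=L(s,\sym^2\varphi)$, and let $\varrho$ run over its nontrivial zeros. For $1\le\sigma\le2$, the Hadamard product gives
\begin{equation}\label{eq:hadamard}
\frac{L'}{L}(\sigma)=\sum_\varrho\re\frac1{\sigma-\varrho}+O(\log T),\qquad\Big(\frac{L'}{L}\Big)'(\sigma)=-\sum_\varrho\frac1{(\sigma-\varrho)^2}+O(1).
\end{equation}
Put $\sigma_R=1+R/\log T$. By (\ref{eq:eighth}), the first sum is $O(\log T)$ for $\sigma\ge\sigma_1$. The standard zero-free region and \cite{GHL} give $|1-\varrho|\gg1/\log T$. So for $1\le\sigma\le\sigma_1$ each term of that sum is at most a constant times its value at $\sigma_1$. Hence
$$\log\cL=\log L(\sigma_1)+O(1)=\sum_p\frac{\lambda(p)^2-1}{p^{\sigma_1}}+O(1)=\sum_{p\le T}\frac{\lambda(p)^2-1}{p}+O(1),$$
again by (\ref{eq:eighth}). The bound $S\ll\log T$ follows from the Euler product.

By (\ref{eq:eighth}) and H\"older's inequality, there is an absolute $c>0$ with $\sum_{p\le T^c}\lambda(p)^2p^{-1}\log p\le\frac12\log T$. Give each squarefree $T^c$-smooth $n$ the weight $\lambda(n)^2/n$. By Markov's inequality at least half of the total weight lies on $n\le T$. Since $\sum_{T^c<p\le T}\lambda(p)^2/p\ll1$, the total weight is $\gg\cL\log T$.
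\end{proof}

\begin{lem}\label{lem:rare}
For $Y\ge10$, there are $O_K(\log\log Y)$ forms with $T\le Y$ and $\cL\log T\le K$.
\end{lem}
\begin{proof}
For such a form $\sum_{p\le T}\lambda(p)^2/p\ll_K1$. Put $x_p=\log p/\log T$. For fixed $R$,
$$(\sigma_R-1)^2\Big(\frac{L'}{L}\Big)'(\sigma_R)=-1+\sum_p\frac{\lambda(p)^2}{p}(Rx_p)^2e^{-Rx_p}+o(1).$$
The sums over $p$ for $R=2,4,8,\dots$ add up to $O_K(1)$, using (\ref{eq:eighth}) for $p>T$. So one of them, with $R\ll_K1$, is at most $1/2$. Then (\ref{eq:hadamard}) gives $\sum_\varrho|\sigma_R-\varrho|^{-2}\gg_K\log^2T$. If no zero has $|1-\varrho|\le R'/\log T$, then
$$\sum_\varrho\frac1{|\sigma_R-\varrho|^2}\le\sum_\varrho\frac4{|\sigma_{R'}-\varrho|^2}\le\frac{4\log T}{R'}\sum_\varrho\re\frac1{\sigma_{R'}-\varrho}\ll\frac{\log^2T}{R'}.$$
So there is a zero with $|1-\varrho|\ll_K1/\log T$.

Now we use the log-free density theorem of \cite{ThZ}. It says that the cusp forms on $\mathrm{PGL}_3$ over $\mathbb Q$ of analytic conductor at most $Q$ have altogether $O(Q^{C(1-\sigma)})$ zeros with $\re\varrho>\sigma$ and $|\operatorname{Im}\varrho|\le1$, where $C$ is absolute. Distinct level one forms have distinct symmetric squares \cite{Ra}. Thus $O_K(1)$ of our forms have $\sqrt Y\le T\le Y$, and the lemma follows.
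\end{proof}

\subsection{Two standard inequalities}
Let $\cS$ be a set of primes $\le X$, and put $\Pi_\cS=\prod_{p\in\cS}(1-1/p)$. An integer is $\cS$-free if it has no prime factor in $\cS$. By the upper bound sieve, an interval of length $y\gg X^{1/4}$ contains $O(y\Pi_\cS)$ such integers. Using an Euler product for $m\le X$, we deduce that
\begin{equation}\label{eq:sieve}
\sum_{\substack{x\le m\le xX\\ m\ \cS\text{-free}}}\frac1m\ll\Pi_\cS\log X\qquad\text{for all }x>0.
\end{equation}
For $H\ge1$ and any $t_0$, majorizing an interval by the Fej\'er kernel gives
\begin{equation}\label{eq:mvt}
\int_{t_0}^{t_0+H}\Big|\sum_n\frac{r(n)}{n^{1+it}}\Big|^2dt\ll H\sum_{|\log(n/n')|\le1/H}\frac{|r(n)r(n')|}{nn'}.
\end{equation}

\section{Decomposition by frequency}

Fix a smooth $\chi\ge0$ supported in $[1/4,4]$, with $\sum_{k\in\Z}\chi(4^kx)=1$ for $x>0$. The letter $\theta$ always denotes a power of $1/2$, and $\theta_0$ is a small such power. Put
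$$\chi_\theta(t)=\chi\Big(\frac{T-t}{\theta^2T}\Big),\qquad\hat f_\theta=\hat f\chi_\theta.$$
As $\hat f$ is real, $f_\theta(-u)=\overline{f_\theta(u)}$. Define $\eta\in C_c^\infty(-1,1)$ by $\eta(t/T)=1-\sum_{\theta\le\theta_0}\chi_\theta(|t|)$ for $|t|<T$. Then $0\le\eta\le1$, and $\eta(\tau)=1$ for $|\tau|\le1-4\theta_0^2$. Write
\begin{equation}\label{eq:split}
f=f_{\mathrm{bulk}}+2\re\sum_{\substack{\theta\le\theta_0\\ \theta^2T\ge T^{d_0}}}f_\theta+f_{\mathrm{edge}},\qquad\hat f_{\mathrm{bulk}}(t)=\hat f(t)\eta(t/T).
\end{equation}
The transform of $f_{\mathrm{edge}}$ is supported on $|t|\ge T-4T^{d_0}$. By (\ref{eq:subconvex}) and $\cL\gg1/\log T$,
\begin{equation}\label{eq:edge}
\|f_{\mathrm{edge}}\|_2=o(1),\qquad\|f\|_2^2=o(T).
\end{equation}

The next lemma is a case of the theorem of Christianson, Toth and Zelditch \cite{CTZ}; see also \cite[Section 3]{JJ}. We recall the proof, which is local.

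\begin{lem}\label{lem:bulk}
Fix $\theta_0$ and a real $\psi\in C_c^\infty(\R)$. As $T\to\infty$,
$$\|\psi f_{\mathrm{bulk}}\|_2^2\to\frac2\pi\int_{-1}^1\frac{\eta(\tau)^2d\tau}{\sqrt{1-\tau^2}}\,\|\psi\|_2^2,\qquad\|\psi f\|_2\ge\|\psi f_{\mathrm{bulk}}\|_2+o(1).$$
\end{lem}
\begin{proof}
Put $\mathsf D=-i\hbar\partial_u$. The commutator of $\psi$ and $\eta(\mathsf D)$ has norm $O(\hbar)$. So $\psi f_{\mathrm{bulk}}=\eta(\mathsf D)\psi f+o(1)$ in $L^2$ by (\ref{eq:edge}). This gives the second claim.

In the coordinates $z=ie^{u+is}$, the form $\varphi$ is even in $s$ and satisfies $\hbar^2\varphi_{ss}=-\mathsf P\varphi$, where $\mathsf P=(1+\hbar^2/4)\sec^2s-\mathsf D^2$. Let $b(\tau)=\eta(\tau)^2/(1-\tau^2)$ and $\mathsf B=\psi\,b(\mathsf D)\,\psi$. With inner products taken in $u$, put
$$\mathcal E(s)=\hbar^2\langle\mathsf B\varphi_s,\varphi_s\rangle+\re\langle\mathsf B\mathsf P\varphi,\varphi\rangle.$$
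Then $\mathcal E(0)=\|\eta(\mathsf D)\psi f\|_2^2+O(\hbar\|f\|_2^2)$, and
$$\mathcal E'(s)=\re\langle[\mathsf P,\mathsf B]\varphi,\varphi_s\rangle+\re\langle\mathsf B(\partial_s\mathsf P)\varphi,\varphi\rangle\ll_{\psi,\theta_0}\int_{\operatorname{supp}\psi}(\varphi^2+\hbar^2\varphi_s^2)du$$
for $|s|\le1$. By QUE, a smooth average of $\mathcal E(s)$ over $|s|\le\epsilon$ therefore equals $\mathcal E(0)+O(\epsilon)+o(1)$.

QUE also evaluates this average. Since $\varphi$ is microlocalized on the circles $\sigma^2+\tau^2=\sec^2s$, we may insert a cutoff in the variable $\sigma$ dual to $s$. On these circles the symbol is $2\psi^2b(\tau)\sigma^2$. At $s=0$ this is $2\psi^2\eta(\tau)^2$. Take the mean over the circle and let $\epsilon\to0$.
\end{proof}

From now on $\theta\le\theta_0$ and $\theta^2T\ge T^{d_0}$.

\begin{lem}\label{lem:V}
There are an absolute $C_0$ and a smooth $V_\theta$, supported on $|u-\log\theta T|\le C_0$, such that
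\begin{equation}\label{eq:V}
f_\theta(u)=e^{-u/2}\sum_n\frac{\lambda(n)}{n}V_\theta(u+\log n)+O(T^{-100})\qquad(u\ge-\log T).
\end{equation}
We have $\hat V_\theta(t)\ll\cL^{-1/2}$, and $\hat V_\theta(t)\ll T^{-100}(1+|t|)^{-2}$ unless $1/8\le(T-t)/(\theta^2T)\le8$. For $v\ge-\log T$,
\begin{equation}\label{eq:trivial}
\int_v^{v+1}|f_\theta|^2\ll(\theta+e^{-v})(1+e^v/\theta)^{0.51}.
\end{equation}
\end{lem}
\begin{proof}
Truncate (\ref{eq:f}) at $n\le T^5$. For $u\ge-2\log T$ the error is negligible, by the exponential decay of $K_{iT}$. Both $f$ and its truncation are $T^{O(1)}$ on $\R$. The multiplier $\chi_\theta$ has kernel $O_A(\theta^2T(1+\theta^2T|u|)^{-A})$. So for $u\ge-\log T$ we get $f_\theta$, with negligible error, on replacing $w$ in the truncated sum by $w_\theta$, where $\hat w_\theta=\hat w\chi_\theta$.

On the support of $\chi_\theta$, Stirling's formula gives $(\log\hat w)'=i\log\theta T+O(1)$ and $(\log\hat w)^{(k)}\ll_k(\theta^2T)^{1-k}$ for $k\ge2$. Integrating by parts,
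$$w_\theta(u)\ll_AT(\theta^2T|u-\log\theta T|)^{-A}\qquad\text{if }|u-\log\theta T|\ge C_0/2.$$
Take $V_\theta(u)=e^{u/2}\xi_0(u-\log\theta T)w_\theta(u)$, where $\xi_0$ is a fixed cutoff equal to $1$ on $[-C_0/2,C_0/2]$. This gives (\ref{eq:V}). The transform $\hat V_\theta$ is the convolution of $\hat w_\theta\ll(\cL\theta T)^{-1/2}$ with a function of size $O_A((\theta T)^{1/2}(1+|t|)^{-A})$, which gives the bounds for it.

On $[v,v+1]$ only $n\asymp N=\theta Te^{-v}$ occur in (\ref{eq:V}). By Plancherel and (\ref{eq:mvt}), the integral in (\ref{eq:trivial}) is $\ll\cL^{-1}e^{-v}(\theta^2T+N)N^{-2}\sum_{n\ll N}\lambda(n)^2$, up to a negligible term. Now apply (\ref{eq:RS}).
\end{proof}

\section{Shifted sums without the Ramanujan conjecture}

Fix a large absolute constant $P_0$. Put $\beta_p=\alpha_p$ for $p<P_0$ and $\beta_p=3\alpha_p$ for $p\ge P_0$. We may assume that $\beta_p\le p^{1/9}$ for all $p$.

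In this section $2\le X\le T$, $H\ge1$, and $\cS$ is a set of primes $\le X$. Further $\cW$ is an interval contained in $[N,NX]\cap[T^{1/10},T]$, where $N\ge HX^{1/4}$.

\begin{defn}
A multiplicative function $g\ge0$ is admissible if it is supported on $\cS$-free integers and $g(p^k)\le(k+1)\beta_p^k$. For any sequence $F\ge0$, put
$$\cC(F)=H\sum_{\substack{n,n'\in\cW,\ n\ne n'\\|\log(n/n')|\le1/H}}\frac{F(n)F(n')}{nn'}.$$
\end{defn}

For $a\in\{1,7/6\}$ put
$$e_a(x)=\begin{cases}\frac43(x^{3a/2}-1),&0\le x\le1,\\[2pt]\frac13(x^2-1)+\frac43(x^{(3a-1)/2}-1),&x\ge1.\end{cases}$$
Then
\begin{equation}\label{eq:ea}
e_1(x)\le x^2-1-\tfrac13(x-1)^2,\qquad e_a(x)=2a(x-1)+O((x-1)^2).
\end{equation}
Indeed $x^2-1-e_1(x)$ equals $\frac23(x-1)^2$ for $x\ge1$, and $(y-1)^2(y^2+\frac23y+\frac13)$ for $x=y^2\le1$.

\begin{prop}\label{prop:shifted}
For admissible $g$ and $a\in\{1,7/6\}$,
$$\cC(g^a)\ll\Pi_\cS^2\,\log X\,\exp\Big(\sum_{p\le T,\ p\notin\cS}\frac{e_a(g(p))}{p}\Big).$$
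\end{prop}
\begin{proof}
For $i\ge0$ let $J_i$ be the set of primes in $(T^{2^{-i-1}},T^{2^{-i}}]$, and let $h_i=2^{15i/16}/3000$. Call $i$ large for $n$ if $\Omega_{J_i}(n)>h_i$. We sort the pairs $(n,n')$ by the greatest $i$ which is large for $n$ or $n'$. If there is none, we put $i=-1$ and $h_{-1}=0$. By symmetry we may assume, when $i\ge0$, that $i$ is large for $n$.

Fix $i$ and put $y=T^{2^{-i-1}}$. Since $\sum_l2^{-l}h_l<1/100$, the $y$-smooth parts of $n$ and $n'$ are at most $T^{1/100}$. Define multiplicative functions $G$ and $G'$, supported on $\cS$-free integers, by the following values at powers of primes $p\notin\cS$:
$$G=\max(1,g^2),\quad G'=g^{3a/2}G^{-1/4}\quad(p\le y);\qquad G=\max(1,g^7),\quad G'=1\quad(p>y).$$
Then $g^a\le G^{1/6}G'^{2/3}$. By H\"older's inequality, the contribution of our pairs is at most $\Sigma_1^{1/6}\Sigma_2^{1/6}\Sigma_3^{2/3}$. Here $\Sigma_1,\Sigma_2,\Sigma_3$ are the sums of $G(n)$, $G(n')$, $G'(n)G'(n')$ over these pairs, with weight $H/(nn')$ and with $n,n'$ both $\cS$-free.

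We start with $\Sigma_2$. For fixed $n'$ there are $O(\Pi_\cS n'/H)$ choices of $n$. Next, $G\le\mathbf 1_{\cS\text{-free}}*G_1$, where $G_1(p)=G(p)-1$ and $G_1(p^k)=G(p^k)$ for $p\notin\cS$, $k\ge2$. So (\ref{eq:sieve}) gives
$$\Sigma_2\ll\Pi_\cS^2\log X\prod_{p\le T,\ p\notin\cS}\Big(1+\sum_{k\ge1}\frac{G_1(p^k)}{p^k}\Big).$$
The factor at $p\le y$ is $1+(G(p)-1)/p+O(p^{-3/2})$, and the factor at $p>y$ is $1+O(\beta_p^7/p)$. By (\ref{eq:eighth}) we have $\sum_{p\in J_l}\beta_p^8/p\ll2^l$, hence $\sum_{p\in J_l}\beta_p^7/p\ll2^{7l/8}$. Therefore
$$\Sigma_2\ll\Pi_\cS^2\log X\exp\Big(\sum_{p\le y,\ p\notin\cS}\frac{G(p)-1}{p}+O(2^{7i/8})\Big).$$
In $\Sigma_1$, for $i\ge0$, we first insert the factor $\exp((\Omega_{J_i}(n)-h_i)/20)\ge1$. As $e^{1/20}\beta_p^7/p\le0.91$, the factors at $p>y$ are still $1+O(\beta_p^7/p)$. So $\Sigma_1$ satisfies the same bound, multiplied by $e^{-h_i/20}$.

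In $\Sigma_3$ we may suppose that $n'=n+k$ with $n\in(N',2N']$ and $1\le k\ll N'/H$, for $O(\log X)$ values of $N'$. Fix $k$ and the $y$-smooth parts $d,d'\le T^{1/100}$ of $n,n+k$. Then $n$ lies in one class modulo $[d,d']$. The variable of this progression must avoid at most two classes modulo each $p\le y$, unless there is no such $n$ at all. The progression has $\gg T^{1/20}$ terms and $y\le T$. So by the upper bound sieve, the number of such $n$ is $O(N')$ times their natural density. Summing over $d,d'$, the sum of $G'(n)G'(n+k)$ is
$$\ll N'\prod_{p\le y}\int_{\Z_p}G'(p^{v_p(x)})G'(p^{v_p(x+k)})dx.$$
We have $G'(p^l)\ll l^2p^{5l/36}$. So the integral is $1+2(G'(p)-1)/p+O(p^{-3/2})$ if $p\nmid k$, and at most $1+O(p^{-1/2})$ if $p\mid k$. The product $\prod_{p\mid k}(1+O(p^{-1/2}))$ is bounded on average over $k$. Thus
$$\Sigma_3\ll\log X\exp\Big(\sum_{p\le y}\frac{2(G'(p)-1)}{p}\Big).$$

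For $p\le y$ outside $\cS$ we have $\frac13(G(p)-1)+\frac43(G'(p)-1)=e_a(g(p))$. Also $e_a\ge-4/3$ and $\sum_{y<p\le T}1/p\ll i+2$. So our pairs contribute at most the claimed bound times $\exp(O(2^{7i/8})-h_i/120)$. This is summable over $i$.
\end{proof}

\section{Test vectors for the glancing range}\label{sec:test}

Let $X$ exceed a large absolute constant. Let $\Theta$ be the set of $\theta$ with $X\le1/\theta<X^{1.1}$ and $\theta^2T\ge T^{d_0}$. We assume that $\Theta$ is not empty, so $X\le T^{1/2}$. Put
$$f_X=\sum_{\theta\in\Theta}f_\theta,\qquad\|g\|_*^2=\int_0^\infty|g(u)|^2e^{-4u/5}du.$$
The sum in (\ref{eq:split}) is the sum of $f_X$ over $X=\theta_0^{-1.1^b}$, $b=0,1,2,\dots$. We call these values of $X$ the blocks. Recall $D(X)$ from (\ref{eq:D}).

\begin{prop}\label{prop:block}
We have $\|f_X\|_*\ll e^{-D(X)/16}+X^{-1/10}$.
\end{prop}

\begin{cor}\label{cor:blocks}
For $K\ge0$ there are $O(K+1)$ blocks with $D(X)\le K$. Moreover
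$$\sum_{X:\ D(X)\ge K}\|f_X\|_*\ll e^{-K/17}+\theta_0^{1/10}.$$
\end{cor}

The corollary follows from $\lambda^2+(|\lambda|-1)^2\ge1/2$, which gives $D(X)+D(X')\ge\frac12\log\frac{\log X'}{\log X}-O(1)$ for $X<X'$. The rest of this section proves the proposition.

\subsection{The test vector}
Call $p$ tame if $p\ge P_0$ and $|\lambda(p)|\le4$. For $j\ge0$ let $I_j$ be the set of tame primes in $(X^{2^{-j-1}},X^{2^{-j}}]$, and put $k_j=2^{j/2}/400$. Only $j\ll\log\log X$ are needed. Define
$$L_j(t)=\sum_n\frac{\lambda(n)}{n^{1+it}},\qquad M_j(t)=\sum_n\frac{\mu(n)\lambda(n)}{n^{1+it}},$$
where $n$ runs over the products of at most $k_j$ primes of $I_j$. Write
$$M(t)=\prod_jM_j(t)=\sum_\ell\frac{m(\ell)}{\ell^{1+it}}.$$
Since $\sum_j2^{-j}k_j<1/100$, both $M$ and $\prod_jL_j$ have length at most $X^{1/100}$.

Our test vector is $\sum_\ell m(\ell)\ell^{-3/2}\varphi(z/\ell)$. The corresponding piece of its restriction is
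$$\tilde f_X(u)=\sum_\ell\frac{m(\ell)}{\ell^{3/2}}f_X(u-\log\ell).$$

\begin{lem}\label{lem:compare}
We have $\|f_X\|_*\le2\|\tilde f_X\|_*$.
\end{lem}
\begin{proof}
As $|f_X|$ is even, $\|f_X(\cdot-\log\ell)\|_*\le\sqrt2\,\ell^{2/5}\|f_X\|_*$. Now $m(1)=1$, and for large $P_0$
$$\sum_{\ell>1}|m(\ell)|\ell^{-11/10}\le\prod_{p\ge P_0}(1+4p^{-11/10})-1\le\frac14.\qedhere$$
\end{proof}

For $j\ge-1$ let $\mu_j$ be the real measure with $\hat\mu_j=\overline M\prod_{i>j}L_i$. It is supported on $|x|\le\frac1{100}\log X$, and its total variation is $(\log X)^{O(1)}$.

\begin{lem}\label{lem:mu}
We have $|\hat\mu_j(t)|\le e^{O(j+2)}$ for all $t$.
\end{lem}
\begin{proof}
The sum of $|\lambda(n)|e^{\Omega_{I_i}(n)}/n$ over all $n$ composed of primes of $I_i$ is $O(1)$. So $L_i$ and $M_i$ are bounded, and they differ from the complete Euler products by $O(e^{-k_i})$. The two complete local factors at $p$ multiply to $1+O(p^{-2})$. Hence $|L_i\overline{M_i}|\le1+O(e^{-k_i}+\sum_{p\in I_i}p^{-2})$, and the product of these over $i>j$ is bounded. There remain $j+1$ bounded factors $\overline{M_i}$.
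\end{proof}

\subsection{Reduction to integers without small prime factors}
Put $\cS_j=\bigcup_{i>j}I_i$. Define $r_j(n)=\lambda(n)$ if $n$ is $\cS_j$-free and $\Omega_{I_j}(n)>k_j$, and $r_j(n)=0$ otherwise. For $j=-1$ we drop the second condition, and we set $I_{-1}=\emptyset$, $k_{-1}=0$. Sorting $n$ by the greatest $j$ with $\Omega_{I_j}(n)>k_j$ gives an identity of formal Dirichlet series,
\begin{equation}\label{eq:classes}
\sum_n\frac{\lambda(n)}{n^{1+it}}=\sum_{j\ge-1}\Big(\prod_{i>j}L_i(t)\Big)\sum_n\frac{r_j(n)}{n^{1+it}}.
\end{equation}

Fix an integer $v$ with $0\le v\le0.6\log X$, and put
$$H=T/X^2,\qquad N=Te^{-v}X^{-1.12},\qquad\cW=[N,NX^{0.14}].$$
Then $N\ge T^{0.14}$ and $N\ge HX^{0.28}$, so Section 4 applies.

Fix two smooth cutoffs with values in $[0,1]$. The first, $\xi$, is compactly supported and equals $1$ on $[-C_0-1,C_0+1]$. The second, $\chi^*$, is supported in $[1/16,16]$ and equals $1$ on $[1/8,8]$. Put $\xi_\theta(x)=\xi(x-v+\log\theta T)$ and $\chi^*_\theta(t)=\chi^*((T-t)/(\theta^2T))$. The supports of the $\chi_\theta^*$ have bounded overlap and lie in $|t-T|\le16H$. For a sequence $r$ define
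$$\nu_{j,r}=\mu_j*\sum_{n\in\cW}\frac{r(n)}{n}\delta_{-\log n},\qquad Q_j(r)=\sum_{\theta\in\Theta}\int_\R\big|\widehat{\xi_\theta\nu_{j,r}}(t)\big|^2\chi^*_\theta(t)dt.$$
Note that $Q_j^{1/2}$ is a seminorm.

\begin{lem}\label{lem:Q}
We have
\begin{equation}\label{eq:reduce}
\|\tilde f_X\|_{L^2[v,v+1]}\ll(\cL e^v)^{-1/2}\sum_jQ_j(r_j)^{1/2}+T^{-1}.
\end{equation}
If $|r|\le|\lambda|$, then
\begin{equation}\label{eq:Q}
Q_j(r)\le e^{O(j+2)}\big(\cC(|r|)+\cL X^{-0.3}e^{1.51v}\big).
\end{equation}
\end{lem}
\begin{proof}
By (\ref{eq:V}), up to a negligible error,
$$\tilde f_X(u)=e^{-u/2}\sum_{\theta\in\Theta}(V_\theta*\nu)(u),\qquad\nu=\sum_{\ell,n}\frac{m(\ell)\lambda(n)}{\ell n}\delta_{\log(\ell/n)}.$$
For $u\in[v,v+1]$ we may replace $\nu$ by $\xi_\theta\nu$ in the term $\theta$. On the support of $\xi_\theta$ we have $n/\ell\asymp\theta Te^{-v}$. Any number within a factor $X^{1/100}$ of this lies in the interior of $\cW$. So (\ref{eq:classes}) gives $\xi_\theta\nu=\sum_j\xi_\theta\nu_{j,r_j}$. Now (\ref{eq:reduce}) follows from Plancherel, the bounds for $\hat V_\theta$ and the bounded overlap.

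By Cauchy--Schwarz, $|\widehat{\xi_\theta\nu_{j,r}}|^2\ll|\hat\xi|*|\hat\nu_{j,r}|^2$. The right side does not depend on $\theta$. So Lemma \ref{lem:mu} and (\ref{eq:mvt}) give
$$Q_j(r)\ll\int_\R\frac{|\hat\nu_{j,r}(t)|^2dt}{(1+|t-T|/H)^2}\le e^{O(j+2)}\Big(\cC(|r|)+H\sum_{n\in\cW}\frac{\lambda(n)^2}{n^2}\Big).$$
By (\ref{eq:RS}), the last term is $\ll\cL(H/N)(T/N)^{0.51}\le\cL X^{-0.3}e^{1.51v}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:block}]
Let $g_j(n)=|\lambda(n)|e^{\Omega_{I_j}(n)}$ on $\cS_j$-free integers, and $g_j(n)=0$ elsewhere. It is admissible for $\cS=\cS_j$, and $|r_j|\le e^{-k_j}g_j$. The tame primes in $I_0\cup\dots\cup I_j$ have $\sum1/p\ll j+2$. So Proposition \ref{prop:shifted}, (\ref{eq:ea}) and Lemma \ref{lem:L1} give
$$\frac{\cC(g_j)}{\cL}\le e^{O(j+2)}\log X\exp\Big(-\sum_{\substack{p\le X\\ p\text{ tame}}}\frac{1+\lambda(p)^2}{p}-\sum_{\text{other }p\le T}\frac{(|\lambda(p)|-1)^2}{3p}\Big).$$
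For $x\ge4$ we have $(x-1)^2/3\ge1+x^2/8$. Hence every prime in $[P_0,X]$ contributes at least $(1+\lambda(p)^2/8)/p$ to the two sums, and the factor $\log X$ cancels. We get
\begin{equation}\label{eq:Cj}
\cC(|r_j|)\le e^{O(j+2)-2k_j}\,\cL\,e^{-D(X)/8}.
\end{equation}
Insert this into Lemma \ref{lem:Q} and sum over $j\ll\log\log X$. For $0\le v\le0.6\log X$ this gives
\begin{equation}\label{eq:unit}
\|\tilde f_X\|_{L^2[v,v+1]}\ll e^{-v/2}e^{-D(X)/16}+X^{-1/8}e^{0.26v},
\end{equation}
which is summable against $e^{-2v/5}$.

For $v>0.6\log X$ we apply (\ref{eq:trivial}) to each $f_\theta(\cdot-\log\ell)$. The shift costs at most a factor $\ell^{1/2}$ in norm, and $\sum|m(\ell)|/\ell\ll(\log X)^4$. So these $v$ contribute to $\|\tilde f_X\|_*^2$ at most
$$(\log X)^{O(1)}\sum_{v>0.6\log X}e^{-0.8v}\big(X^{-0.49}e^{0.51v}+X^{0.561}e^{-0.49v}\big)\ll X^{-1/5}.$$
Lemma \ref{lem:compare} completes the proof.
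\end{proof}

\section{Further saving from large primes}

When $D(X)$ is bounded, $|\lambda(p)|$ is close to $0$ below $X$ and close to $1$ above $X$. Proposition \ref{prop:block} then gives only $O(1)$.

\begin{prop}\label{prop:large}
Fix $K$. Along any sequence of pairs $(\varphi,X)$ with $D(X)\le K$, $X\to\infty$ and $\log T/\log X\to\infty$, we have $\|f_X\|_*\to0$.
\end{prop}

\subsection{A divisibility matrix}
Let $2\le h\le P$ and $2\le R\le P$. For integers $Y$ and $1\le l\le hP$, let $\bA(Y,l)$ be the symmetric matrix indexed by the primes in $(P,RP]$, with zero diagonal and with
$$\bA(Y,l)_{pp'}=\#\{Y<m\le Y+l:\ pp'\mid m\}-\frac{l}{pp'}\qquad(p\ne p').$$

\begin{lem}\label{lem:matrix}
Suppose that the residues of $Y$ modulo these primes are independent and uniform. Then for integers $q\ge1$, the operator norm satisfies
$$\E\|\bA(Y,l)\|^{2q}\ll_q(R^2h\log^2P)^q.$$
\end{lem}
\begin{proof}
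Let $\bv_p\in\R^l$ be the indicator of $\{m:p\mid Y+m\}$, and let $\bu_p=\bv_p-1/p$. The entries of $\bv_p$ add up to $l/p+O(1)$, so $\langle\bu_p,\bu_{p'}\rangle=\bA_{pp'}+O(1/P)$ for $p\ne p'$. Thus $\bA$ differs by $O(R)$ in norm from the off-diagonal part $\mathbf B$ of the Gram matrix of the $\bu_p$.

Put $\omega=1+\max_m\sum_p\bv_p(m)$. Each $\sum_p\bv_p(m)$ has a bounded exponential moment, and $l\le P^2$. So $\E\omega^q\ll_q\log^qP$. By Schur's test, a matrix whose columns are some of the $\bu_p$ has squared norm $O(h\omega)$. For $p\ne p'$ we have $\langle\bv_p,\bv_{p'}\rangle\in\{0,1\}$, and this differs from $\langle\bu_p,\bu_{p'}\rangle$ by $O(h/P)$. So for each $p'$,
$$\sum_{p\ne p'}\langle\bu_p,\bu_{p'}\rangle^2\ll h\omega+RP(h/P)^2\ll Rh\omega.$$
For $x\in\R^l$, the large sieve gives
$$\sum_p\E\langle x,\bu_p\rangle^2=\sum_p\frac1{p^2}\sum_{a=1}^{p-1}\Big|\sum_mx_me^{2\pi iam/p}\Big|^2\ll R^2|x|^2.$$

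Choose a set $J$ of our primes by fair coin tosses. Then $\mathbf B$ is four times the mean of its block $\mathbf B_{J\times J^c}$, so it suffices to treat one such block. Let $U$ have columns $\bu_p$, $p\in J$, and put $s_{p'}=U^t\bu_{p'}$. The squared norm of the block is $\|\sum_{p'\notin J}s_{p'}s_{p'}^t\|$. Given $U$, the summands are independent.

The matrix Rosenthal inequality \cite[Theorem A.1]{CGT} says that independent positive semidefinite $d\times d$ matrices $W_i$ satisfy
$$\E\Big\|\sum W_i\Big\|^q\ll_q\Big\|\sum\E W_i\Big\|^q+\log^q(3d)\,\E\max_i\|W_i\|^q.$$
By the estimates above, $\|\sum\E W_i\|\ll R^2\|U\|^2\ll R^2h\omega$ and $\|W_i\|\ll Rh\omega$. Averaging over $U$ proves the lemma.
\end{proof}

In the next lemma $v$ is fixed, $X=T^{o(1)}$, and $H,N,\cW$ are as in Section \ref{sec:test}.

\begin{lem}\label{lem:sample}
Fix $A\ge1$ and an integer $d\ge1$. Let $b$ be smooth and supported in $\cW$. Suppose that, for some $Q,Z>0$,
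\begin{equation}\label{eq:b}
\int_0^\infty\Big(|b|^2+\Big|\frac{yb'}{H}\Big|^2\Big)\frac{dy}{y}\ll Q,\qquad|b|+\Big|\frac{yb'}{H}\Big|\ll XZ.
\end{equation}
Let $X\le P\le X^A$, $R=X^{1/100}$, and $\Phi(y)=\sum_{P<p\le RP}x_pp^{-1}b(py)$ with $|x_p|\le2$. Then
$$\sum_{d\mid m}\frac{|\Phi(m)|^2}{m}=\frac1d\int_0^\infty|\Phi(y)|^2\frac{dy}{y}+O_{A,d}\big(X^{-1/25}Q+X^{-1}Z^2\big).$$
\end{lem}
\begin{proof}
Replacing $b(y)$ by $b(dy)$, we may assume that $d=1$. Put $h=X^{1/4}$, so that $h\ll y/H$ on the support of $b$. Expand the square. We have
$$\frac{|b(n)|^2}{n}\ll\frac1h\int_n^{n+h}(|b|^2+h^2|b'|^2)\frac{dy}{y},$$
and the multiples of $p$ are more than $h$ apart. So the terms $p=p'$ contribute $O(Q/h)$ to each side.

Let $\bc(y)$ be the vector with entries $c_p(y)=\overline{x_p}\,b(y/p)y^{-1/2}$. Substitute $y=pp'm$. The terms $p\ne p'$ contribute to the difference of the two sides exactly
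\begin{equation}\label{eq:stieltjes}
\sum_{p\ne p'}\int\overline{c_p(y)}\,c_{p'}(y)\,d\Big(\Big\lfloor\frac{y}{pp'}\Big\rfloor-\frac{y}{pp'}\Big).
\end{equation}
Let $\Lambda$ be the power of $2$ in $(hP/2,hP]$. By (\ref{eq:b}), the function $F=|\bc|^2+\Lambda^2|\bc'|^2$ satisfies $\int F\,dy\ll RPQ$ and $F(y)\ll RPX^2Z^2/y$. Cut (\ref{eq:stieltjes}) into windows $(Y,Y+\Lambda]$ with $\Lambda\mid Y$. Integrating by parts, a window contributes
$$\ll\frac{1+\max_{l\le\Lambda}\|\bA(Y,l)\|}{\Lambda}\int_Y^{Y+\Lambda}F\,dy.$$
Call the window bad if the maximum exceeds $Rh^{3/4}$. The other windows contribute $\ll R^2h^{-1/4}Q\le X^{-1/25}Q$ in total.

Each of the $O(\log X)$ relevant dyadic ranges of $y$ contains at least $T^{1/2}$ windows. The trace of $\bA(Y,l)^{2q}$ is a sum of at most $(RP)^{2q}$ bounded terms. Each is periodic in $Y$, with an odd period of size at most $(RP)^{2q}=T^{o(1)}$. So the mean of the trace over these windows is its expectation in the model of Lemma \ref{lem:matrix}, up to $o(1)$. By Markov's inequality, the proportion of bad windows is
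$$\ll_q\Lambda RP\,(h^{-1/2}\log^2P)^q.$$
This is smaller than any given power of $1/X$ if $q$ is large in terms of $A$. Since always $\|\bA\|\le RP$, the pointwise bound for $F$ shows that the bad windows contribute $O(X^{-1}Z^2)$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:large}}
The bounds (\ref{eq:reduce})--(\ref{eq:unit}) show that large $v$ and large $j$ contribute arbitrarily little to $\|\tilde f_X\|_*$. So it suffices to prove that $Q_j(r_j)=o(\cL)$ for fixed $j$ and $v$. Implied constants may now depend on $K,j,v$.

Put $\cS=\cS_j$ and $Z=\exp\big(\sum_{X<p\le T}(|\lambda(p)|-1)/p\big)$. From $D(X)\le K$ and Lemma \ref{lem:L1},
\begin{equation}\label{eq:step}
\sum_{p\le X,\ p\notin\cS}\frac{1+\lambda(p)^2}{p}\ll1,\qquad\Pi_\cS\asymp\frac1{\log X},\qquad\cL\asymp\frac{Z^2}{\log X}.
\end{equation}
Fix large constants $A$ and $B$. Let $\cP$ be the set of primes in $(X,X^A]$ with $|\lambda(p)|\le2$. Using $D(X)\le K$ and Cauchy--Schwarz,
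$$\sum_{p\in\cP}\frac1p=\log A+O(1),\qquad\sum_{p\in\cP}\frac{|\lambda(p)|-1}{p}\ll\sqrt{\log A}.$$
Let $g$ be the admissible function with $g(p^k)=2^k$ for $p\in\cP$, and $g(p^k)=|\lambda(p^k)|$ for $p\notin\cS\cup\cP$. Then $|r_j|\le g$. Write $r_j=r'+r''+r$ as follows:
\begin{enumerate}
\item $r'$ is the part of $r_j$ on integers with $\Omega_\cP(n)=0$;
\item $r''$ is the part with $\Omega_\cP(n)\ge1$ and $g(n)>BZ$;
\item $r$ is the part with $\Omega_\cP(n)\ge1$ and $g(n)\le BZ$.
\end{enumerate}

For $r'$ we apply Proposition \ref{prop:shifted} with $a=1$, after setting $g$ equal to zero at powers of primes in $\cP$. Recall that $e_1(0)=-4/3$. For $r''$ we use $|r''|\le(BZ)^{-1/6}g^{7/6}$ and take $a=7/6$. By (\ref{eq:ea}) and (\ref{eq:step}),
\begin{equation}\label{eq:tails}
\cC(|r'|)\ll\frac{Z^2}{\log X}A^{-4/3}e^{O(\sqrt{\log A})}\ll\frac{\cL}{A},\qquad\cC(|r''|)\ll_A\frac{(BZ)^{-1/3}Z^{7/3}}{\log X}\ll\frac{\cL}{B^{1/3}}.
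\end{equation}
We shall show that $Q:=Q_j(r)=o(\cL)$ for fixed $A,B$. The proposition then follows from (\ref{eq:Q}) and (\ref{eq:tails}), on letting $B\to\infty$ and then $A\to\infty$. From here on constants may also depend on $A,B$.

\smallskip
\emph{Step 1: duality.} Define $F_\theta$ by $\hat F_\theta=\widehat{\xi_\theta\nu_{j,r}}\,\chi_\theta^*$, and put
$$\Psi(x)=2\pi\sum_{\theta\in\Theta}\int(\xi_\theta F_\theta)(x+x')\,d\mu_j(x'),\qquad b(y)=y^{iT}\overline{\Psi(-\log y)}.$$
Then $b$ is supported in $\cW$, and by Plancherel
\begin{equation}\label{eq:dual}
Q=\sum_n\frac{r(n)b(n)}{n^{1+iT}}.
\end{equation}
The function $\sum_\theta|\hat F_\theta|$ is supported in $|t-T|\le16H$ and has squared $L^2$ norm $O(Q)$. Let $\Xi$ be its convolution with $(1+|t|)^{-10}$. By Lemma \ref{lem:mu},
\begin{equation}\label{eq:Xi}
|\hat\Psi|\ll\Xi,\qquad\Xi(t)\asymp\Xi(t')\ \text{ if }|t-t'|\le1,\qquad\int\Big(1+\frac{|t-T|^2}{H^2}\Big)\Xi(t)^2dt\ll Q.
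\end{equation}
This gives the first bound in (\ref{eq:b}).

For the second bound, note that $|r|\le BZ$ and $\theta^2T\le H\le N$. So $\sum_{n\in\cW}|r(n)|n^{-1}\delta_{-\log n}$ has mass $O(Z/(\theta^2T))$ on each interval of length $1/(\theta^2T)$. The multiplier $\chi_\theta^*$ has kernel $O(\theta^2T(1+\theta^2T|x|)^{-2})$. Differentiating $e^{iTx}$ times this kernel costs a factor $O(H)$. Hence $|b|+|yb'/H|\ll Z(\log X)^{O(1)}$, which is more than enough.

\smallskip
\emph{Step 2: extracting a prime.} Put $\gamma(m)=r_j(m)/(1+\Omega_\cP(m))$ if $2g(m)\le BZ$, and $\gamma(m)=0$ otherwise. Ramar\'e's identity
$$r(n)=\sum_{pm=n,\ p\in\cP}\lambda(p)\gamma(m)$$
holds unless $p^2\mid n$ for some $p\in\cP$. In that case both sides are $O(Z)$. Such $n\in\cW$ have $\sum1/n\ll X^{-1}\log X$, and $\sum_n|b(n)|^2/n\ll Q$ by (\ref{eq:b}). So they contribute $O(ZX^{-1/3}Q^{1/2})$ to (\ref{eq:dual}).

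Cut $\cP$ into $O(1)$ ranges $(P,RP]$ with $R=X^{1/100}$. One range contributes $\sum_m\gamma(m)m^{-1-iT}\Phi(m)$, where $\Phi$ is as in Lemma \ref{lem:sample}, with $x_p=\lambda(p)p^{-iT}$ on $\cP$ and $x_p=0$ elsewhere. Fix a large $z_0$, and let $W$ be the product of the primes of $\cS$ up to $z_0$. By (\ref{eq:sieve}) and (\ref{eq:step}), the relevant $m$ satisfy $\sum|\gamma(m)|^2/m\ll Z^2$. So the range contributes
$$\ll Z\Big(\sum_{(m,W)=1}\frac{|\Phi(m)|^2}{m}\Big)^{1/2}.$$

\smallskip
\emph{Step 3: passing to an integral.} By (\ref{eq:mvt}), the integral of $|\sum_{p\in\cP\cap(P,RP]}\lambda(p)p^{-1-it}|^2$ over any unit interval is $\ll\sum_{p>X}1/(p\log p)\ll1/\log X$. With Plancherel and (\ref{eq:Xi}), this gives
$$\int_0^\infty|\Phi(y)|^2\frac{dy}{y}\ll\frac{Q}{\log X}.$$
Apply Lemma \ref{lem:sample} for each $d\mid W$ and use M\"obius inversion. Since $\prod_{p\mid W}(1-1/p)\ll1/\log z_0$ by (\ref{eq:step}),
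$$\sum_{(m,W)=1}\frac{|\Phi(m)|^2}{m}\ll\frac{Q}{\log z_0\log X}+O_{z_0}\big(X^{-1/25}Q+X^{-1}Z^2\big).$$
Putting this into (\ref{eq:dual}) and solving for $Q$, we get
$$Q\ll\frac{Z^2}{\log z_0\log X}+O_{z_0}(X^{-1/25}Z^2)\ll\Big(\frac1{\log z_0}+o(1)\Big)\cL.$$
As $z_0$ is arbitrary, $Q=o(\cL)$.\qed

\section{Application to mass equidistribution on the split torus}

\begin{theo}\label{thm:bound}
Fix $0<a<b$. Every normalized even Hecke--Maass cusp form $\varphi$ for $\mathrm{SL}_2(\Z)$ satisfies
$$\int_a^b\varphi(iy)^2\frac{dy}{y}\asymp_{a,b}1.$$
\end{theo}
\begin{proof}
Let $\psi\in C_c^\infty(\R)$ be real. Since $|f_X|$ is even, $\|\psi f_X\|_2\ll_\psi\|f_X\|_*$. So (\ref{eq:split}) and (\ref{eq:edge}) give
\begin{equation}\label{eq:final}
\|\psi f\|_2=\|\psi f_{\mathrm{bulk}}\|_2+O_\psi\Big(\sum_X\|f_X\|_*\Big)+o(1).
\end{equation}
Fix $\theta_0$. For large $T$ the upper bound follows from Lemma \ref{lem:bulk} and Corollary \ref{cor:blocks} with $K=0$. The lower bound is in Lemma \ref{lem:bulk}. For the finitely many remaining forms, $f$ is real analytic and is not identically zero by (\ref{eq:f}).
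\end{proof}

\begin{theo}\label{thm:equi}
Along any sequence of even forms with $T\to\infty$ and $L(1,\sym^2\varphi)\log T\to\infty$, the limit (\ref{eq:young}) holds for every continuous compactly supported $\psi$ on $(0,\infty)$.
\end{theo}

\begin{cor}\label{cor:count}
Fix $\psi$ and $\epsilon>0$. For $Y\ge10$, the number of even forms with $T\le Y$ for which the two sides of (\ref{eq:young}) differ by more than $\epsilon$ is $O_{\psi,\epsilon}(\log\log Y)$.
\end{cor}

\begin{proof}
Fix $K$, and consider a block with $D(X)\le K$. By Lemma \ref{lem:L1} and (\ref{eq:eighth}),
$$\log(\cL\log T)\le\sum_{p\le T}\frac{\lambda(p)^2}{p}+O(1)\le K+O\Big(\frac{\log T}{\log X}\Big).$$
So $\log T/\log X\to\infty$ uniformly over such blocks. There are $O(K+1)$ of them, and each has $X\ge1/\theta_0$. By Proposition \ref{prop:large},
$$\lim_{\theta_0\to0}\ \limsup_{T\to\infty}\sum_{X:\ D(X)\le K}\|f_X\|_*=0.$$
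By Corollary \ref{cor:blocks}, the other blocks contribute $O(e^{-K/17}+\theta_0^{1/10})$. In (\ref{eq:final}) let $T\to\infty$, then $\theta_0\to0$, then $K\to\infty$. Lemma \ref{lem:bulk} gives $\|\psi f\|_2^2\to2\|\psi\|_2^2$ for all real $\psi\in C_c^\infty(\R)$. This proves the theorem.

By the theorem, there is $K=K(\psi,\epsilon)$ such that every form counted in the corollary has $T\le K$ or $\cL\log T\le K$. Now apply Lemma \ref{lem:rare}.
\end{proof}

\begin{rem}
The hypothesis on $\cL$ is used only to exclude blocks for which $D(X)$ is bounded and $X$ is a fixed power of $T$. For such a block we know only $\|f_X\|_*\ll1$. This is all that separates Theorem \ref{thm:equi} from the full conjecture (\ref{eq:young}).
\end{rem}

\begin{theo}\label{thm:axis}
As $T\to\infty$ through all even forms,
$$\int_0^\infty\varphi(iy)^2\frac{dy}{y}\sim4\Big(\log T+\frac{L'}{L}(1,\sym^2\varphi)\Big)\asymp\log T.$$
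\end{theo}
\begin{proof}
We have $\kappa''=(4\pi^2e^{2u}-T^2)\kappa$, and $\kappa,\kappa'\ll\exp(-e^u)$ for $e^u\ge T$. For every $x$,
\begin{equation}\label{eq:kappa}
\int_x^{x+1}\kappa^2\ll\frac1{\cL T},\qquad\int_x^{x+1}\kappa'^2\ll\frac T\cL.
\end{equation}
In the first bound, the range $e^u\ge T/20$ is covered by (\ref{eq:w}). The rest is covered by the classical estimate $K_{iT}(y)\ll e^{-\pi T/2}T^{-1/2}$ for $y\le T/2$. For the second bound, multiply the differential equation by $\kappa$ times a cutoff and integrate by parts.

Put $\kappa_n(u)=\kappa(u+\log n)$. Differentiating the Wronskian of $\kappa_m$ and $\kappa_n$, we get from (\ref{eq:f})
$$f(u)^2=\sum_n\frac{\lambda(n)^2}{n}w(u+\log n)^2+e^{-u}\mathcal O'(u),\qquad\mathcal O=\sum_{m\ne n}\lambda(m)\lambda(n)\frac{\kappa_m'\kappa_n-\kappa_m\kappa_n'}{4\pi^2(m^2-n^2)}.$$
The weighted Hilbert inequality \cite{MoV}, for the points $n^2$, gives
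$$|\mathcal O|^2\ll\sum_n\frac{\lambda(n)^2\kappa_n'^2}{n}\sum_n\frac{\lambda(n)^2\kappa_n^2}{n}.$$
So $\int_v^{v+1}|\mathcal O|\ll S$ for $v\ge0$, by (\ref{eq:kappa}), with $S$ as in Lemma \ref{lem:L1}. For $U\ge0$, (\ref{eq:w}), (\ref{eq:kappa}) and (\ref{eq:RS}) give
$$\Delta(U):=\sum_n\frac{\lambda(n)^2}{n}\int_{U+\log n}^\infty w^2=2\zeta(2)S+O(e^U).$$
Given $U_0\ge0$, choose $U\in[U_0,U_0+1]$ with $\mathcal O(U)\ll S$. Integrate by parts on $[U,\infty)$, and use Theorem \ref{thm:bound} on $[0,U]$. We obtain
$$\int_0^\infty f^2=2\zeta(2)S+O(e^{-U_0}S)+O_{U_0}(1).$$
Since $S\asymp\log T$ and $f$ is even, $\int_\R f^2\sim4\zeta(2)S$.

It remains to identify $\zeta(2)S$. Let $E(z,s)$ be the standard Eisenstein series. The integral $\int\varphi^2E(z,s)y^{-2}dxdy$ has residue $1$ at $s=1$. By unfolding, it is a constant multiple of
$$\pi^{-s}\frac{\Gamma(s/2)^2\Gamma(s/2+iT)\Gamma(s/2-iT)}{\Gamma(s)}\cdot\frac{\zeta(s)L(s,\sym^2\varphi)}{\zeta(2s)}.$$
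So its constant Laurent coefficient is $\log T+\frac{L'}{L}(1,\sym^2\varphi)+O(1)$. On the other hand, on the standard fundamental domain the constant Laurent coefficient of $E(z,s)$ is $y-\frac3\pi\log y+O(1)$. The integral of $\varphi^2y$ over the part $y\ge1$ is $\Delta(0)/2=\zeta(2)S+O(1)$. Since $\log y\le\epsilon y+O_\epsilon(1)$, the other terms contribute $o(S)$. Thus $\zeta(2)S\sim\log T+\frac{L'}{L}(1,\sym^2\varphi)$.
\end{proof}

\begin{thebibliography}{GHL}
\bibitem[CGT]{CGT} R. Chen, A. Gittens and J. Tropp, \emph{The masked sample covariance estimator: an analysis via matrix concentration inequalities}, arXiv:1109.1637.
\bibitem[CTZ]{CTZ} H. Christianson, J. Toth and S. Zelditch, \emph{Quantum ergodic restriction for Cauchy data: interior QUE and restricted QUE}, Math. Res. Lett. 20 (2013).
\bibitem[DZ]{DZ} S. Dyatlov and M. Zworski, \emph{Quantum ergodicity for restrictions to hypersurfaces}, Nonlinearity 26 (2013).
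\bibitem[EQ1]{EQ1} \emph{Effective quantum unique ergodicity for Hecke--Maass cusp forms}, preprint, arXiv:2612.24668.
\bibitem[EQ2]{EQ2} \emph{Effective quantum unique ergodicity on the modular surface}, preprint, arXiv:2612.22318.
\bibitem[GRS]{GRS} A. Ghosh, A. Reznikov and P. Sarnak, \emph{Nodal domains of Maass forms I}, Geom. Funct. Anal. 23 (2013).
\bibitem[GHL]{GHL} D. Goldfeld, J. Hoffstein and D. Lieman, \emph{An effective zero-free region}, appendix to J. Hoffstein and P. Lockhart, \emph{Coefficients of Maass forms and the Siegel zero}, Ann. of Math. 140 (1994).
\bibitem[Guo]{Guo} C. Guo, \emph{On the $L^2$ restriction norm of large level}, arXiv:2608.04597.
\bibitem[HB]{HB} D. R. Heath-Brown, \emph{Convexity bounds for $L$-functions}, Acta Arith. 136 (2009).
\bibitem[HR]{HR} H. Helfgott and M. Radziwi\l\l, \emph{Expansion, divisibility and parity}, preprint, 2021.
\bibitem[Ho]{Ho} R. Holowinsky, \emph{Sieving for mass equidistribution}, Ann. of Math. 172 (2010).
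\bibitem[Hu]{Hu} Y. Hu, \emph{Test vectors for Waldspurger's period integral and application to the mass equidistribution on nonsplit torus}, arXiv preprint, 2016.
\bibitem[Iw]{Iw} H. Iwaniec, \emph{Spectral methods of automorphic forms}, 2nd ed., Amer. Math. Soc., 2002.
\bibitem[JJ]{JJ} S. Jang and J. Jung, \emph{Quantum unique ergodicity and the number of nodal domains of eigenfunctions}, J. Amer. Math. Soc. 31 (2018).
\bibitem[Kim]{Kim} H. Kim, \emph{Functoriality for the exterior square of $\mathrm{GL}_4$ and the symmetric fourth of $\mathrm{GL}_2$}, with appendices by D. Ramakrishnan and by H. Kim and P. Sarnak, J. Amer. Math. Soc. 16 (2003).
\bibitem[KS]{KS} H. Kim and F. Shahidi, \emph{Cuspidality of symmetric powers with applications}, Duke Math. J. 112 (2002).
\bibitem[Li]{Li} E. Lindenstrauss, \emph{Invariant measures and arithmetic quantum unique ergodicity}, Ann. of Math. 163 (2006).
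\bibitem[MR]{MR} K. Matom\"aki and M. Radziwi\l\l, \emph{Multiplicative functions in short intervals}, Ann. of Math. 183 (2016).
\bibitem[MV]{MV} P. Michel and A. Venkatesh, \emph{The subconvexity problem for $\mathrm{GL}_2$}, Publ. Math. IH\'ES 111 (2010).
\bibitem[MoV]{MoV} H. Montgomery and R. Vaughan, \emph{Hilbert's inequality}, J. London Math. Soc. (2) 8 (1974).
\bibitem[NT]{NT} M. Nair and G. Tenenbaum, \emph{Short sums of certain arithmetic functions}, Acta Math. 180 (1998).
\bibitem[Ra]{Ra} D. Ramakrishnan, \emph{Modularity of the Rankin--Selberg $L$-series, and multiplicity one for $\mathrm{SL}(2)$}, Ann. of Math. 152 (2000).
\bibitem[So]{So} K. Soundararajan, \emph{Quantum unique ergodicity for $\mathrm{SL}_2(\Z)\backslash\mathbb H$}, Ann. of Math. 172 (2010).
\bibitem[ST]{ST} K. Soundararajan and J. Thorner, \emph{Weak subconvexity without a Ramanujan hypothesis}, Duke Math. J. 168 (2019).
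\bibitem[SZ1]{SZ1} Q. Sun and Q. Zhang, \emph{Quantum variance for Hecke--Maass cusp forms on the vertical geodesic}, arXiv:2610.27454.
\bibitem[SZ2]{SZ2} Q. Sun and Q. Zhang, \emph{Restricted quantum unique ergodicity under generalized Lindel\"of conjecture}, arXiv:2611.10676.
\bibitem[ThZ]{ThZ} J. Thorner and A. Zaman, \emph{An unconditional $\mathrm{GL}_n$ large sieve}, Adv. Math. 378 (2021).
\bibitem[ToZ]{ToZ} J. Toth and S. Zelditch, \emph{Quantum ergodic restriction theorems: manifolds without boundary}, Geom. Funct. Anal. 23 (2013).
\bibitem[Yo]{Yo} M. Young, \emph{The quantum unique ergodicity conjecture for thin sets}, Adv. Math. 286 (2016).
\end{thebibliography}

\end{document}
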